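# Finite clusters in slightly supercritical percolation: the mean-field exponents above $p_c$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangle condition implies the supercritical mean-field exponents $\gamma'=1$ and $\Delta'=2$ on every unimodular transitive graph. On $\mathbb Z^d$ with $d\ge 11$ we determine the volume and radius tails of finite clusters at $p_c+\varepsilon$, at all scales, up to constants in the prefactor and the exponent. In particular, the supercritical correlation length has order $\varepsilon^{-1/2}$, and a very large finite cluster has a cost of order $\varepsilon^{5/2}$ per unit of surface.

## 1. Introduction

Consider Bernoulli bond percolation on an infinite, connected, locally finite, vertex-transitive graph $G=(V,E)$ of degree $\Delta$. Let $K$ be the cluster of a root $o$, and put
$$\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y),\qquad \chi(p)=\mathbb E_p|K|,\qquad \theta(p)=\mathbb P_p(|K|=\infty).$$
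We regard $\tau=\tau_{p_c}$ as a matrix. The *triangle condition* is $\nabla:=\tau^3(o,o)<\infty$. On $\mathbb Z^d$ with $d>6$ it follows from
$$\tau(x,y)\asymp(1+\|x-y\|)^{2-d},\tag{1.1}$$
where $\|\cdot\|$ is the sup norm. Building on Hara and Slade [HS] and Hara [Ha], the non-backtracking lace expansion of Fitzner and van der Hofstad [FH1, FH2] proves (1.1) for the nearest-neighbour lattice in all dimensions $d\ge11$.

### Previous results

The triangle condition gives $\gamma=\beta=1$ and $\delta=2$ [AN, BA]. Under (1.1), sharp radius tails are known at $p_c$ [KN] and below $p_c$ [HMS, CHS]. Much less was known about finite clusters above $p_c$.

* For fixed $p>p_c$ on $\mathbb Z^d$, the volume tail is $\exp(-\Theta(n^{(d-1)/d}))$ and the radius tail is exponential [ADS, CCN, KZ, GM]. Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST] proved the analogous statement for all transitive graphs. These results do not give the behaviour as $p\downarrow p_c$.
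* Duminil-Copin, Kozma and Tassion [DKT] bounded the correlation length by $\exp(C(p-p_c)^{-2})$ in general dimension.
* Hutchcroft [H1] proved $\gamma'=1$ and $\Delta'=2$ on nonamenable graphs satisfying the $L^2$ boundedness condition. He noted that the case of $\mathbb Z^d$ was open even for very large $d$.
* Gu, Hutchcroft and Li [GHL] recently found the order of the diffusivity, the time constant and the slab thresholds in high dimensions. They state that a sharp theory of large finite clusters remains open.

### New results

Throughout, $p=p_c+\varepsilon$ with $0<\varepsilon\le\varepsilon_0$. The constants $c,C,\varepsilon_0>0$ depend only on the graph unless stated otherwise.

**Theorem 1.** *Let $G$ be unimodular (for example, a Cayley graph) and satisfy the triangle condition. For all $n\ge1$,*
$$c\,n^{-1/2}e^{-C\varepsilon^2n}\le \mathbb P_p(n\le|K|<\infty)\le C\,n^{-1/2}e^{-c(\varepsilon^2n)^{2/3}}.$$
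*Consequently, for each $k\geq1$,*
$$\mathbb E_p\big[|K|^k;\,|K|<\infty\big]\asymp_k\varepsilon^{1-2k},$$
*so that $\gamma'=1$ and $\Delta'=2$. Moreover, $\theta$ is Lipschitz on $[0,p_c+\varepsilon_0]$.*

On $\mathbb Z^d$, let $\operatorname{Rad}K=\sup_{x\in K}\|x\|$ and
$$\Phi(n)=\min\big\{\varepsilon^2n,\ \varepsilon^{5/2}(n/\varepsilon)^{(d-1)/d}\big\}.$$

**Theorem 2.** *Consider the nearest-neighbour lattice $\mathbb Z^d$ with $d\ge11$, or with any $d>6$ for which (1.1) holds. For all $n,r\ge1$,*
$$c\,n^{-1/2}e^{-C\Phi(n)}\le\mathbb P_p(n\le|K|<\infty)\le C\,n^{-1/2}e^{-c\Phi(n)},\tag{1.2}$$
$$c\,r^{-2}e^{-C\sqrt\varepsilon\, r}\le\mathbb P_p(r\le\operatorname{Rad}K<\infty)\le C\,r^{-2}e^{-c\sqrt\varepsilon\, r}.\tag{1.3}$$

By (1.3), the supercritical correlation length (see [G, §§8.4–8.5]) has order $\varepsilon^{-1/2}$, that is, $\nu'=1/2$. Estimate (1.2) locates the crossover from tree-like to surface-order decay at $n\asymp\varepsilon^{1-d/2}$. This is the mass of the infinite cluster in one correlation box.

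### Method

Section 3 shows that a finite cluster pays $\varepsilon^2$ times a certain conductance, which is at least a constant times its capacity. It starts from the cluster repulsion argument of [H2, DERST] and extends the differential inequality of Duminil-Copin and Tassion [DT] from a point to a set. Section 4 shows that clusters have large capacity, using an exploration with auxiliary Poisson "scouts". Section 6 improves capacity to surface area on $\mathbb Z^d$. We do not use the Grimmett–Marstrand theorem.

## 2. Preliminaries

We use the Harris and BK inequalities and Russo's formula freely [G]. Write $K(x)$ for the cluster of $x$, and $K_D(x)$ for its cluster in the subgraph induced by $D$. We rely on the following published results.

**(F1)** [AN, BA; see also S, Ko, H3] Under the hypotheses of Theorem 1,
$$\chi(s)\asymp(p_c-s)^{-1}\ \ (s<p_c),\qquad \mathbb P_{p_c}(|K|\ge n)\asymp n^{-1/2},\qquad\theta(p)\asymp\varepsilon .$$

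**(F2)** [AN] For $s<p_c$, the matrix $\tau_s$ is positive semidefinite. Hence $\tau^3(x,y)\le\nabla$. The tree-graph inequalities state that
$$\mathbb P_s(y,z\in K(x))\le\sum_w\tau_s(x,w)\tau_s(w,y)\tau_s(w,z),\qquad \mathbb E_s|K|^k\le(2k-3)!!\,\chi(s)^{2k-1}.$$
Summing the moment bounds gives
$$\mathbb E_s\big[|K|e^{|K|/(4\chi(s)^2)}\big]\le2\chi(s).\tag{2.1}$$

**(F3)** [KN, HMS] Under the hypotheses of Theorem 2, let $\pi_s(r)=\mathbb P_s(\operatorname{Rad}K\ge r)$. For $p_c/2\le s\le p_c$,
$$\tau_s(0,x)\le C(1+\|x\|)^{2-d}e^{-c\sqrt{p_c-s}\,\|x\|},$$
$$cr^{-2}e^{-C\sqrt{p_c-s}\,r}\le\pi_s(r)\le Cr^{-2}e^{-c\sqrt{p_c-s}\,r}.$$
The upper bounds extend to all $s\le p_c$ by monotonicity.

**(F4)** [CH, Theorems 1(c) and 2] Under the same hypotheses, let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$ and $\mathbb H=\{x_1\ge0\}$. For distinct $x,y\in\Lambda_r$,
$$\mathbb P_{p_c}(x\leftrightarrow y\text{ in }\Lambda_{2r})\ge c\|x-y\|^{2-d}.$$
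Also, $\mathbb P_{p_c}(|K_{\mathbb H}(0)|\ge n)\le Cn^{-3/4}$.

The next lemma contains two standard changes of measure. Part (a) is the entropy method of [DM, H3].

**Lemma 2.1.** *Let $\mathcal A$ be an event determined by $T=K_D(x)$, and let all parameters lie in $[p_c/2,(1+p_c)/2]$.*

*(a) If $\mathcal A\supset\{|T|\ge m\}$, then $\mathbb P_u(\mathcal A)\le2\mathbb P_q(\mathcal A)+C(u-q)^2\,\mathbb E_q[|T|\wedge m]$.*

*(b) If $\mathcal A\subset\{|T|\le m\}$, then $\mathbb P_q(\mathcal A)^2\le e^{Ch^2m}\,\mathbb P_{q-h}(\mathcal A)\,\mathbb P_{q+h}(\mathcal A)$.*

*Proof.* (a) Explore $T$ until it is exhausted or $m$ vertices are found. This decides $\mathcal A$. The relative entropy of the transcript under $\mathbb P_q$ with respect to $\mathbb P_u$ is at most $C(u-q)^2\mathbb E_q[|T|\wedge m]$. It dominates the squared Hellinger distance, and hence $(\sqrt{\mathbb P_u(\mathcal A)}-\sqrt{\mathbb P_q(\mathcal A)})^2$.

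(b) Each possible open cluster has probability $f(q)=q^a(1-q)^b$ with $a+b\le\Delta m$. We have $f(q)^2\le e^{Ch^2m}f(q-h)f(q+h)$. Sum over clusters using Cauchy–Schwarz. ∎

Part (a) with $q=p_c$ gives
$$\mathbb P_p(|K|\ge m)\le Cm^{-1/2}\ \ (m\le\varepsilon^{-2}),\qquad\mathbb E_p[1\wedge\varepsilon^2|K|]\le C\varepsilon.\tag{2.2}$$
On $\mathbb Z^d$, put $L=\lceil\varepsilon^{-1/2}\rceil$. Applying (a) to $\{\operatorname{Rad}K\ge r\}\cup\{|K|\ge r^4\}$, and to the half-space cluster, gives
$$\pi_{p_c+2\varepsilon}(r)\le Cr^{-2}\ \ (r\le L),\qquad\mathbb P_p(|K_{\mathbb H}(0)|\ge\varepsilon^{-2})\le C\varepsilon^{3/2}.\tag{2.3}$$

The following lemma supplies the prefactors in our tail bounds.

**Lemma 2.2.** *Suppose that $Y\ge-C_0\varepsilon^2|K|$ on $\{|K|<\infty\}$ and that $\mathbb E_p[e^Y;|K|<\infty]\le1+C_0\varepsilon$. Then, for $t>0$,*
$$\mathbb P_p(Y\ge t,\ |K|<\infty)\le \frac{C(C_0)\,\varepsilon}{e^t-1}.$$

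*Proof.* Since $(e^Y-1)_+=e^Y-1+(1-e^Y)_+$,
$$\mathbb E_p[(e^Y-1)_+;|K|<\infty]\le C_0\varepsilon+\theta(p)+\mathbb E_p[1\wedge C_0\varepsilon^2|K|].$$
Now use (2.2) and Markov's inequality. ∎

## 3. Finite clusters have small conductance

Sections 3–5 assume the hypotheses of Theorem 1.

Let $\partial(X,Y)$ be the set of oriented edges from $X$ to $Y$. A *pair* consists of two disjoint vertex sets $A,B$, one of which is cofinite. Put $D=V\setminus(A\cup B)$ and define
$$\mathcal C_u(A,B)=\sum_{(a,x)\in\partial(A,D)}\ \sum_{(y,b)\in\partial(D,B)}\mathbb P_u(x\leftrightarrow y\text{ in }D),$$
$$\Gamma_u(A,B)=|\partial(A,B)|+\mathcal C_u(A,B).$$
The *conductance* $\Gamma_u$ is symmetric in $A,B$ and increasing in $u$. Every path from $A$ to $B$ contains a *crossing*, meaning a subpath from $A$ to $B$ whose interior lies in $D$. Each term of $\Gamma_u$ bounds the probability of an open crossing with given first and last edges.

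For finite $A$, set
$$\gamma(A)=\inf\{\Gamma_{p_c+\varepsilon/2}(A,B):B\text{ cofinite},\ B\cap A=\emptyset\}.$$

**The growth process.** Given a pair, assign independent labels to edges. Labels are uniform on $[0,1]$ for edges inside $D$, and uniform on $[p_c,1]$ for edges between $D$ and $A\cup B$. For $u\ge p_c$, let $B_u$ consist of $B$ and all vertices joined to $B$ by a path in $B\cup D$ with labels at most $u$. Thus $B_{p_c}=B$ almost surely.

Let $D_u=D\setminus B_u$. Given the process up to time $u$, the labels on $\partial(D_u,B_u)$ are uniform on $[u,1]$, those inside $D_u$ are uniform on $[0,1]$, and all are independent. So $(B_u)$ is a finite-state Markov chain. Each $(y,b)\in\partial(D_u,B_u)$ fires at rate $1/(1-u)$ and adds the $u$-cluster of $y$ in $D_u$. In particular,
$$\frac{d}{du}\mathbb E|\partial(A,B_u)|=\frac{\mathbb E\,\mathcal C_u(A,B_u)}{1-u}.\tag{3.1}$$

**Proposition 3.1.** *We have $\mathbb E_p[e^{\varepsilon^2\gamma(K)/32};|K|<\infty]\le1$. Consequently, for $t>0$,*
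$$\mathbb P_p(|K|<\infty,\ \varepsilon^2\gamma(K)\ge t)\le\frac{C\varepsilon}{e^{t/32}-1}.\tag{3.2}$$

*Proof.* Let $q=p_c+3\varepsilon/4$. For finite $A$, put
$$\psi(A)=\sum_{(a,x)\in\partial(A,V\setminus A)}\mathbb P_q(x\leftrightarrow\infty\text{ in }V\setminus A).$$

We first show that $\psi(A)\ge\varepsilon\gamma(A)/8$. Take a finite $\Lambda\supset A$, grow $B=V\setminus\Lambda$, and let $f(u)=\mathbb E|\partial(A,B_u)|$. By (3.1), $f'+f\ge\gamma(A)$ on $[p_c+\varepsilon/2,q]$. Since $f$ is nonnegative and increasing,
$$f(q)\ge\tfrac\varepsilon4\big(\gamma(A)-f(q)\big),$$
so $f(q)\ge\varepsilon\gamma(A)/8$. Each label is at most $q$ with probability at most $q$. Therefore $f(q)$ is bounded by the sum defining $\psi(A)$, with $\infty$ replaced by $V\setminus\Lambda$. Let $\Lambda\uparrow V$.

Next write $\omega_p=\omega_q\cup\zeta$, where $\zeta$ is an independent percolation of density $\delta=(p-q)/(1-q)\ge\varepsilon/4$. Let $I$ be the union of the infinite clusters of $\omega_q$. If $o\notin I$, let $K'$ be the $\omega_p$-cluster of $o$ in $V\setminus I$, and put $\Psi=|\partial(K',I)|$.

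The cluster $K$ is finite exactly when $o\notin I$, $K'$ is finite, and $\zeta$ contains no edge of $\partial(K',I)$. In that case $K=K'$. Conditioning on $\omega_q$ and on $\zeta$ inside $V\setminus I$ gives
$$\mathbb E[(1-\delta)^{-\Psi};|K|<\infty]\le1.$$
Given $K=A$ with $A$ finite, the edges not touching $A$ have their original law. Hence $\mathbb E[\Psi\mid K=A]=\psi(A)$. Jensen's inequality yields $\mathbb E_p[e^{\delta\psi(K)};|K|<\infty]\le1$, which proves the first claim. Lemma 2.2 gives (3.2). ∎

**Lemma 3.2.** *For every finite $A$ and every nonzero measure $\mu\geq0$ on $A$, of total mass $|\mu|$,*
$$\gamma(A)\ge c\,|\mu|^2/\langle\mu,\tau\mu\rangle.$$

*Proof.* Fix a cofinite $B$ disjoint from $A$, and let $s<p_c$ and $\chi=\chi(s)$. If $x\leftrightarrow y$, let $P_{xy}$ be the set of vertices lying on every open path from $x$ to $y$. Otherwise let $P_{xy}=\emptyset$. Put $Z_{xy}=\mu(P_{xy})$.

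The size of $P_{xy}$ is at least the number of open pivotal edges for $x\leftrightarrow y$. The mass-transport principle and Russo's formula therefore give
$$\sum_{x,y}\mathbb E_sZ_{xy}=|\mu|\sum_y\mathbb E_s|P_{oy}|\ge|\mu|\,s\chi'(s).$$
Any two vertices of $P_{xy}$ lie on a common self-avoiding open path from $x$ to $y$. By BK,
$$\sum_{x,y}\mathbb E_sZ_{xy}^2\le2\chi^2\langle\mu,\tau\mu\rangle.$$
If $Z_{xy}>0$ and $y\in B$, such a path contains a crossing from $A$ to $B$. By BK again,
$$\sum_{x,y}\mathbb P_s(Z_{xy}>0)\le\chi^2\,\Gamma_{p_c}(A,B)+|V\setminus B|\,\chi.$$
Cauchy–Schwarz now gives
$$\Gamma_{p_c}(A,B)+\frac{|V\setminus B|}{\chi}\ge\frac12\Big(\frac{s\chi'(s)}{\chi^2}\Big)^2\frac{|\mu|^2}{\langle\mu,\tau\mu\rangle}.$$
Finally, $\int_s^{p_c}\chi'/\chi^2=1/\chi(s)\ge c(p_c-s)$. Thus $\chi'/\chi^2\ge c$ along some sequence $s\uparrow p_c$, and we take the limit along it. ∎

## 4. Finite clusters are spread out

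Fix $\kappa\ge1$, and take $\varepsilon$ small depending on $\kappa$. In this section,
$$s=p_c-\kappa\varepsilon,\qquad\chi=\chi(s),\qquad\lambda=1/(16\chi^2)\asymp\kappa^2\varepsilon^2.$$
Let $R$ be a symmetric matrix with $0\le R\le\tau$ and row sums at most $\beta\chi$, where $\beta\ge1$. For $U\subset V$, define
$$w_U(x)=\chi^{-1}\sum_{y\in U}\tau_s(x,y),\qquad\varphi_U(v)=\sup\{w_U(x)^{1/4}:x\sim v\text{ or }R(v,x)>0\}.$$
Both functions are at most $1$. Only the radius bound needs $U\neq V$ or $\kappa\neq1$.

**Proposition 4.1.** *For each $\eta\in(0,1)$ there is $M=M(\eta)$ with the following property. On $\{|K|<\infty\}$ one can define a random set $S\subset K$, using auxiliary randomness, such that:*

*(i) $\langle\mathbf 1_{S'},R\mathbf 1_{S'}\rangle\le3M\beta|S'|$ for every $S'\subset S$.*

*(ii) For each fixed $U\subset V$, the variable*
$$Y_U=\lambda\Big(|(K\setminus S)\cap U|-\eta\sum_{v\in K}\varphi_U(v)\Big)$$
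*satisfies $\mathbb P_p(|K|<\infty,\,Y_U\ge t)\le C_\kappa\varepsilon/(e^t-1)$ for all $t>0$.*

*Proof.* **Exploration.** Write $\omega_p=\omega_s\cup\zeta$, where $\zeta$ is independent with density $\rho=(p-s)/(1-s)$. Then $\rho\chi\le C$ uniformly in $\kappa$. Call the clusters of $\omega_s$ *blobs*.

Start with the blob $T_0$ of $o$. Repeatedly test, in a fixed order, an untested edge leaving the current set. If it belongs to $\zeta$, add the blob of its outer endpoint. This produces blobs $T_0,T_1,\dots$. If $K$ is finite, the process terminates and their union is $K$. Let $A_j=\bigcup_{i<j}T_i$.

Call $v\in T$ *heavy in $T$* if $(\tau\mathbf 1_T)(v)>M$. Call $v\in T_j$ *crowded* if $(R\mathbf 1_{A_j})(v)>M\beta$. Let $S$ consist of the vertices of $K$ that are neither heavy in their blob nor crowded.

For $S'\subset S$, pairs of vertices in the same blob contribute at most $M|S'|$ to $\langle\mathbf 1_{S'},R\mathbf 1_{S'}\rangle$. Pairs in different blobs contribute at most $2M\beta|S'|$. This proves (i).

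**Scouts and charges.** Let $\alpha=\eta/(8\beta\chi^2)$. As soon as a blob is added, including $T_0$, each of its vertices $v$ releases an independent Poisson process of *scouts* with intensity $\alpha R(v,\cdot)$. We reveal the blob at each scout's location. Scouts do not affect the sequence $(T_j)$.

For a small constant $b>0$, define
$$F_U(T)=\min\big\{|T\cap U|,\ \#\{v\text{ heavy in }T\}+b\chi^2\big\}.$$
When a blob $T$ is first revealed, charge it $2|T\cap U|$ if a scout revealed it, and $F_U(T)$ otherwise. Let $Z$ be the total charge. We claim that if $\eta Mb\ge8$, then on $\{|K|<\infty\}$,
$$\mathbb E[Z\mid\omega_s,\zeta]\ge|(K\setminus S)\cap U|.\tag{4.1}$$

If $T_j$ has fewer than $b\chi^2$ crowded vertices, its charge is at least $F_U(T_j)\ge|(T_j\setminus S)\cap U|$. Otherwise, the number of scouts sent from $A_j$ into $T_j$ is Poisson with mean at least $\alpha M\beta b\chi^2\ge1$. A scout then reveals $T_j$ first with probability at least $1/2$, so its expected charge is at least $|T_j\cap U|$. This proves (4.1).

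**Exponential moments.** Given all revealed information, the blob of an unrevealed vertex $x$ is stochastically dominated by $K(x)$ under $\mathbb P_s$. Both charges are increasing functions $F$ of the blob, with $F(T)\le2|T|$. For such $F$, evaluated at $K(x)$, Cauchy–Schwarz and (2.1) give
$$\mathbb E_s[e^{\lambda F}-1]\le\lambda\,\mathbb E_s[Fe^{2\lambda|K(x)|}]\le2\lambda(\chi\,\mathbb E_sF)^{1/2}.\tag{4.2}$$

By (F2), $\mathbb E_s\langle\mathbf 1_{K(x)},\tau\mathbf 1_{K(x)}\rangle\le\chi\nabla$. By (F1), $\mathbb E_s[|K|\wedge b\chi^2]\le C\sqrt b\,\chi$. Hence
$$\mathbb E_sF_U(K(x))\le\chi\min\{w_U(x),\delta_0\},\qquad\delta_0=\nabla/M+C\sqrt b.$$
It follows that a test from $v$ multiplies $e^{\lambda Z}$, in conditional mean, by at most
$$\exp\big(2\rho\chi\lambda\,\delta_0^{1/4}\varphi_U(v)\big).$$
Choose $b$ small and then $M$ large, so that $2\Delta\rho\chi\delta_0^{1/4}\le\eta/2$ and $\eta Mb\ge8$.

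For the scouts of $v$, reveal their positions first and then their blobs one at a time. By (4.2) and the Poisson exponential formula, they multiply $e^{\lambda Z}$, in conditional mean, by at most
$$\exp\big(\alpha\beta\chi\cdot4\lambda\chi\,\varphi_U(v)\big)=\exp\big(\lambda\eta\varphi_U(v)/2\big).$$

Dividing the running value of $e^{\lambda Z}$ by these bounds gives a nonnegative supermartingale. The initial blob contributes $\mathbb E_se^{\lambda|K|}\le1+1/\chi$, and each vertex initiates at most $\Delta$ tests. Fatou's lemma gives
$$\mathbb E\Big[\exp\Big(\lambda Z-\lambda\eta\sum_{v\in K}\varphi_U(v)\Big);|K|<\infty\Big]\le1+1/\chi.$$
By (4.1) and conditional Jensen, the same bound holds for $e^{Y_U}$. Since $Y_U\ge-\lambda|K|$, Lemma 2.2 proves (ii). ∎

Taking $\kappa=1$, $\eta=1/4$ and $U=V$, we obtain
$$\mathbb P_p(n\le|K|<\infty,\ |S|<n/2)\le C\varepsilon e^{-c\varepsilon^2n}\qquad(n\ge\varepsilon^{-2}).\tag{4.3}$$

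## 5. Proof of Theorem 1

**Upper bound.** By (2.2), we may assume $t:=\varepsilon^2n\ge1$. Put $h=\varepsilon t^{-1/3}$ and $u=p_c-h$.

Obtain $\omega_{p_c}$ from $\omega_u$ by sprinkling, and split an open path at its first sprinkled edge. The BK and Harris inequalities give $\tau\le\tau_u+Ch\,\tau_u\tau$ entrywise. Iterating once and using (F2),
$$\tau\le R+Ch^2,\qquad\text{where } R=\min\{\tau,\ \tau_u+Ch\,\tau_u^2\}.$$
The row sums of $R$ are at most $C/h$, so Proposition 4.1 applies with $\beta=Ct^{1/3}$.

If $|S|\ge n/2$, choose $S'\subset S$ of size $\lceil n/2\rceil$. Then
$$\langle\mathbf 1_{S'},\tau\mathbf 1_{S'}\rangle\le Ct^{1/3}n+Ch^2n^2\le Ct^{1/3}n.$$
Lemma 3.2 gives $\varepsilon^2\gamma(K)\ge ct^{2/3}$. By (3.2) and (4.3),
$$\mathbb P_p(n\le|K|<\infty)\le C\varepsilon e^{-ct^{2/3}}.$$
Since $\varepsilon=n^{-1/2}t^{1/2}$, this is the claimed bound after decreasing $c$.

**Lower bound.** By (F1), for a large constant $M$ the event $\mathcal A=\{n\le|K|\le Mn\}$ satisfies $\mathbb P_{p_c}(\mathcal A)\ge cn^{-1/2}$. Also $\mathbb P_{p_c-\varepsilon}(\mathcal A)\le Cn^{-1/2}$. Apply Lemma 2.1(b) with $q=p_c$ and $h=\varepsilon$.

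The moment estimates follow by summing the two tail bounds.

**Lipschitz continuity.** Let $p_c\le p<p'\le p_c+\varepsilon_0$. If $p'-p\ge p-p_c$, then $\theta(p')\le C(p'-p)$ by (F1).

Otherwise, use the monotone coupling. If the $p$-cluster of $o$ is finite and its $p'$-cluster is infinite, some boundary edge of the former is $p'$-open and leads to infinity off that cluster. Hence
$$\theta(p')-\theta(p)\le\Delta\,\frac{p'-p}{1-p}\,\theta(p')\,\mathbb E_p[|K|;|K|<\infty]\le C(p'-p).\qquad∎$$

## 6. Conductance on $\mathbb Z^d$

From now on we assume the hypotheses of Theorem 2. Recall that $L=\lceil\varepsilon^{-1/2}\rceil$.

Let $g\asymp\tau$ be the Green function of simple random walk. The Newtonian capacity of a finite set $X$ is
$$\operatorname{cap}(X)=\max_\mu\big(2|\mu|-\langle\mu,g\mu\rangle\big)=\max_{\mu\ne0}\frac{|\mu|^2}{\langle\mu,g\mu\rangle},$$
where $\mu$ ranges over measures on $X$. It is monotone and subadditive. The first maximum is attained by the equilibrium measure. This has mass $\operatorname{cap}(X)$, and its potential $g\mu$ is at most $1$ everywhere and equal to $1$ on $X$.

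Partition $\mathbb Z^d$ into *boxes* $Lz+[0,L)^d$. The boxes themselves form a copy of $\mathbb Z^d$, and *lines* and *planes* will mean its one- and two-dimensional coordinate sublattices. Put $c_Q(X)=\operatorname{cap}(X\cap Q)\le CL^{d-2}$, and define
$$W(A)=\sum_{\text{lines }\ell}\min\Big\{L^{d-2},\ \sum_{Q\in\ell}c_Q(A)\Big\}.$$

**Proposition 6.1.** *For every finite $A$, we have $\gamma(A)\ge cW(A)$.*

To prove this we thicken both members of a pair, at the price of a bounded factor in the conductance. The thickened sets fill most boxes, and so they must meet along a large interface.

**Lemma 6.2.** *For every pair,*
$$\Gamma_{p_c}(A,B)\ge cL^{2-d}\sum_{Q,Q'\text{ equal or adjacent}}c_Q(A)\,c_{Q'}(B).$$

*Proof.* Let $Q=Lz+[0,L)^d$ and $Q^*=Lz+\Lambda_{4L}$. Let $\mu,\nu$ be the equilibrium measures of $A\cap Q$ and $B\cap Q'$. By (F4),
$$\sum_{x,y}\mu(x)\nu(y)\,\mathbb P_{p_c}(x\leftrightarrow y\text{ in }Q^*)\ge cL^{2-d}c_Q(A)c_{Q'}(B).$$
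Each such connection contains a crossing that starts in $Q^*$. Since $\tau\mu,\tau\nu\le C$, BK bounds the left side by $C$ times the part of $\Gamma_{p_c}(A,B)$ whose initial vertex lies in $Q^*$. Sum over $Q,Q'$, using the bounded overlap of the sets $Q^*$. ∎

**Lemma 6.3.** *For every pair and every $0<h<1-p_c$, there is $u\in[p_c+h/2,p_c+h]$ such that*
$$\mathbb E\,\Gamma_{p_c+h/2}(A,B_u)\le3\Gamma_{p_c+h}(A,B).$$

*Proof.* A union bound gives
$$\mathbb E|\partial(A,B_{p_c+h})|-|\partial(A,B)|\le\frac h{1-p_c}\,\mathcal C_{p_c+h}(A,B).$$
Thus $\mathbb E|\partial(A,B_u)|\le\Gamma_{p_c+h}(A,B)$ for all $u\le p_c+h$. Comparing the same bound with the integral of (3.1), we find $u$ in the stated interval with $\mathbb E\,\mathcal C_u(A,B_u)\le2\mathcal C_{p_c+h}(A,B)$. ∎

**Lemma 6.4.** *Let $X$ be cofinite, and let $(X_u)$ be its growth process for the pair $(\emptyset,X)$. For a sufficiently small constant $c_1>0$, call a box $Q$ vacant if $c_Q(X_{p_c+\varepsilon/8})<c_1L^{d-2}$. Then every finite set $\mathcal Q$ of boxes in a plane satisfies*
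$$\mathbb P(\text{all boxes of }\mathcal Q\text{ are vacant})\le\exp(-cL^{d-6}|\mathcal Q|).$$

*Proof.* Let $U$ be the union of the boxes in the plane. For $z\in U$, call a set $T\ni z$ *regular at $z$* if
$$(g\mathbf 1_T)(z)\le M\qquad\text{and}\qquad|T\cap U|\le ML^4.$$
By (1.1), $\tau^2(z,y)\le C(1+\|z-y\|)^{4-d}$. Since $d>6$, summing over dyadic shells gives
$$\sum_{y\in U}\tau^2(z,y)\le CL^4\sum_{k\ge0}2^{k(6-d)}\le CL^4.$$
For $s<p_c$, (F2) therefore gives
$$\mathbb E_s\big[|K(z)|\,(g\mathbf 1_{K(z)})(z)\big]\le C\chi(s),\qquad\mathbb E_s\big[|K(z)|\,|K(z)\cap U|\big]\le CL^4\chi(s).$$
Fix $M$ so large that $\mathbb E_s[|K(z)|;K(z)\text{ regular at }z]\ge\chi(s)/2$.

Let $D\ni z$ be finite. If $K(z)$ is regular at $z$, then so is $K_D(z)$. Moreover,
$$\mathbb E_s\big[|K(z)|\,\big|\,K_D(z)\big]\le|D|+\chi(s)\,|\partial(K_D(z),D^c)|.$$
Divide by $\chi(s)$ and let $s\uparrow p_c$ to obtain
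$$\mathbb E_{p_c}\big[|\partial(K_D(z),D^c)|;\ K_D(z)\text{ regular at }z\big]\ge\tfrac12.\tag{6.1}$$

Now put $f(X)=\sum_{Q\in\mathcal Q}c_Q(X)$. Consider a state $X$ of the chain in which $c_Q(X)<c_1L^{d-2}$ for all $Q\in\mathcal Q$, and let $D=X^c$. Let $\mu_Q$ be the equilibrium measure of $X\cap Q$, and put
$$Q^\circ=\{z\in Q:g\mu_Q(z)\le1/2\}\subset D.$$
Since $\sum_{z\in Q}g\mu_Q(z)\le Cc_1L^d$, we have $|Q^\circ|\ge L^d/2$ if $c_1$ is small.

Given a set $T$, let $\nu$ put mass $1/(2M)$ on each $z\in T\cap Q^\circ$ at which $T$ is regular. Then $2\langle\nu,g\mu_Q\rangle\le|\nu|$ and $\langle\nu,g\nu\rangle\le|\nu|/2$. Testing the variational formula with $\mu_Q+\nu$ gives $c_Q(X\cup T)\ge c_Q(X)+|\nu|/2$. So adding $T$ increases $f$ by at least
$$Z(T)=\frac1{4M}\#\Big\{z\in T\cap\bigcup_{Q\in\mathcal Q}Q^\circ:\ T\text{ regular at }z\Big\}\le L^4.$$

Each edge $(y,b)\in\partial(D,X)$ fires at rate at least $1$, and adds a set containing the $p_c$-cluster $K_D(y)$. By (6.1),
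$$\sum_{(y,b)}\mathbb E_{p_c}\big[1-e^{-Z(K_D(y))/L^4}\big]\ge\frac1{2L^4}\sum_{(y,b)}\mathbb E_{p_c}Z(K_D(y))\ge\frac{|\mathcal Q|L^{d-4}}{32M}.$$
Consequently
$$\exp\Big(-\frac{f(X_u)}{L^4}+(u-p_c)\frac{|\mathcal Q|L^{d-4}}{32M}\Big),$$
stopped when some $Q\in\mathcal Q$ first has $c_Q(X_u)\ge c_1L^{d-2}$, is a supermartingale. Its initial value is at most $1$. Since $\varepsilon L^2\ge1$, the probability in the lemma is at most $\exp\big(|\mathcal Q|L^{d-6}(c_1-\tfrac1{256M})\big)$. Take $c_1\le1/(512M)$. ∎

*Proof of Proposition 6.1.* Fix a cofinite $B$ disjoint from $A$. Use Lemma 6.3 with $h=\varepsilon/2$ to grow $B$ into $B'$. Given $B'$, the labels inside $D\setminus B'$, and those between $A$ and $D\setminus B'$, have their original law. Use these labels and Lemma 6.3, with $h=\varepsilon/4$ and the roles exchanged, to grow $A$ into $A'$. Then
$$\mathbb E\,\Gamma_{p_c}(A',B')\le9\,\Gamma_{p_c+\varepsilon/2}(A,B).\tag{6.2}$$

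Grow $X=A\cup B$ with the same labels. Then $X_{p_c+\varepsilon/8}\subset A'\cup B'$. Indeed, take a path from $z\in D$ to its first visit of $X$, with labels at most $p_c+\varepsilon/8$. If it meets $B'$, then $z\in B'$. Otherwise $z\in A'$.

Call $Q$ *$A$-full* if $c_Q(A')\ge c_1L^{d-2}/2$, and define *$B$-full* in the same way. Every box is $A$-full, $B$-full or vacant, and all but finitely many are $B$-full.

It suffices to bound the contribution to $W(A)$ from lines in one direction. Partition the boxes into parallel planes containing that direction. Choose deterministic numbers $0\le a_Q\le c_Q(A)$ whose sum on each such line $\ell$ equals $\min\{L^{d-2},\sum_{Q\in\ell}c_Q(A)\}$.

Call $Q$ *safe* if the following holds for every $k\ge1$: every $*$-connected set of $k$ boxes in its plane that comes within distance $k$ of $Q$ has fewer than $k/2$ vacant boxes. Here $*$-connectivity allows diagonal steps. By Lemma 6.4, for small $\varepsilon$,
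$$\mathbb P(Q\text{ is not safe})\le\sum_{k\ge1}C^ke^{-cL^{d-6}k/2}\le\tfrac12.$$
By (6.2), it now suffices to prove the deterministic inequality
$$\Gamma_{p_c}(A',B')\ge c\sum_{Q\text{ safe}}a_Q.\tag{6.3}$$

A $B$-full box $Q$ contributes at least $ca_Q$ in Lemma 6.2, through the term $Q'=Q$.

The remaining boxes of a plane form finite connected components. For such a component $\mathcal U$, let $\partial\mathcal U$ be the set of its boxes adjacent to the infinite component of its complement in the plane. Put $k=|\partial\mathcal U|$. By planar duality, $\partial\mathcal U$ is $*$-connected. It meets every row and column that $\mathcal U$ meets. Hence $\mathcal U$ has diameter less than $k$, and $\sum_{Q\in\mathcal U}a_Q\le kL^{d-2}$.

If $\mathcal U$ contains a safe box, then at least $k/2$ boxes of $\partial\mathcal U$ are $A$-full. Each is adjacent to a $B$-full box, so together they contribute at least $ckL^{d-2}$ in Lemma 6.2. Summing over components proves (6.3). ∎

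We also need an elementary bound on $W$. Suppose the numbers $c_Q(A)$ have sum $m$ on a $k$-dimensional coordinate sublattice of boxes, where $2\le k\le d$. Let $W'$ be the contribution to $W(A)$ from the lines in that sublattice. Then
$$W'\ge c\min\big\{m,\ L^{d-2}(m/L^{d-2})^{(k-1)/k}\big\}.\tag{6.4}$$
To see this, call a line saturated if its sum is at least $L^{d-2}$. Boxes lying on some unsaturated line carry total weight at most $W'$. There are at most $W'/L^{d-2}$ saturated lines. By the Loomis–Whitney inequality, the remaining boxes number at most $(W'/L^{d-2})^{k/(k-1)}$, and each has weight at most $CL^{d-2}$.

## 7. The upper bounds in Theorem 2

We use Proposition 4.1 with
$$R(x,y)=\tau(x,y)\,\mathbf 1\{x,y\text{ lie in the same box}\}.$$
Its row sums are at most $CL^2$, so we may take $\beta=C\kappa$. Part (i) gives
$$c_Q(K)\ge c_{\eta,\kappa}|S\cap Q|\qquad\text{for every box }Q.\tag{7.1}$$

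### 7.1 Volume

By (2.2), we may assume $n\ge\varepsilon^{-2}$. Take $\kappa=1$ and $\eta=1/4$. If $|S|\ge n/2$, then (7.1), (6.4) and Proposition 6.1 give $\varepsilon^2\gamma(K)\ge c\Phi(n)$. Since $d>6$, we have $\Phi(n)\ge(\varepsilon^2n)^{(d-1)/d}\geq1$. So (3.2) and (4.3) give
$$\mathbb P_p(n\le|K|<\infty)\le C\varepsilon e^{-c\Phi(n)}.\tag{7.2}$$
The same lower bound on $\Phi$ lets us replace the prefactor $\varepsilon$ by $n^{-1/2}$, after decreasing $c$.

### 7.2 Radius

Define slabs $H_j=\{jL\le x_1<(j+1)L\}$, and put $v_j=|K\cap H_j|/L^4$. Let $\mathcal E_N$ be the event that $K$ is finite and meets $\{x_1\ge(N+1)L\}$. By symmetry and (2.3), it suffices to prove
$$\mathbb P_p(\mathcal E_N)\le C\varepsilon e^{-cN}\tag{7.3}$$
for all $N$ larger than a constant.

**Step 1: many slabs contain substantial volume.** We claim that for $a>0$ and $J\subset\{1,\dots,N\}$,
$$\mathbb P_p(\mathcal E_N,\ v_j<a\text{ for all }j\in J)\le C\varepsilon\,(Ca)^{|J|}.\tag{7.4}$$

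Give all edges independent uniform labels in $[0,1]$, and call an edge $u$-open if its label is at most $u$. Put
$$s_k=p-(2^k-1)\varepsilon,\qquad r_k=\lfloor L/(4(k+1)^2)\rfloor.$$
For small $\varepsilon$, we have $r_k\ge L/(8(k+1)^2)$ whenever $s_k>0$.

A *launch* from $v\in H_j$ is a self-avoiding path in $H_j$, starting at $v$, such that for some $k\ge0$:

* its first edge has label in $(s_{k+1},s_k]$;
* the rest of the path is $s_k$-open and reaches distance $r_k$ from its second vertex.

By (F3) and (2.3), the probability of a launch from $v$ is at most
$$\sum_{k:\,s_k>0}2d\,2^k\varepsilon\,\pi_{s_k}(r_k)\le CL^{-4}\sum_{k\ge0}2^k(k+1)^4e^{-c\sqrt{(2^k-2)_+}/(k+1)^2}\le C'L^{-4}=:q.$$

Every $p$-open self-avoiding path that crosses $H_j$ from left to right, inside $H_j$, contains a launch. To see this, let $P_k$ be its initial segment up to the first visit of
$$\Big\{x_1=(j+1)L-1-\sum_{i<k}r_i\Big\}.$$
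These segments are nonempty, since $\sum_ir_i<L/2$. The segment $P_0$ is $s_0$-open, and $P_k$ is almost surely not $s_k$-open once $s_k\le0$. Take the first $k$ for which $P_{k+1}$ is not $s_{k+1}$-open. An offending edge of $P_{k+1}$, followed by the rest of $P_k$, is a launch.

Explore $K$ breadth first, revealing one label at a time. Let $\sigma_{j,i}$ be the time at which the $i$th vertex of $H_j$ is discovered. Let $\mathcal G_{j,i}$ be the event that $\sigma_{j,i}<\infty$ and there is a launch from this vertex using only edges that are unrevealed at time $\sigma_{j,i}$.

On $\mathcal E_N$, some branch of the exploration tree crosses each of $H_1,\dots,H_N$. The edges that follow a vertex on this branch are revealed after that vertex is discovered. Therefore the event in (7.4) implies $\bigcap_{j\in J}\mathcal G_{j,i_j}$ for some indices $i_j\le aL^4$.

It also implies the event $\mathcal G_0=\{\operatorname{Rad}K\ge L-1\}$. This has probability at most $C\varepsilon$, and it depends only on edges inside $\Lambda_{L-1}$.

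Fix the indices $i_j$. Let $M^j_t=q$ for $t<\sigma_{j,i_j}$. From time $\sigma_{j,i_j}$ on, let $M^j_t$ be the conditional probability of $\mathcal G_{j,i_j}$ given the first $t$ steps. Let $M^0_t$ be the conditional probability of $\mathcal G_0$.

At time $\sigma_{j,i_j}$, the process $M^j$ can only decrease. Afterwards it is a martingale that changes only when an edge inside $H_j$ is revealed. The relevant edge sets are disjoint, so $M^0_t\prod_{j\in J}M^j_t$ is a supermartingale. Once all the times $\sigma_{j,i_j}$ have occurred, it equals the conditional probability of the intersection of the events. Hence
$$\mathbb P\Big(\mathcal G_0\cap\bigcap_{j\in J}\mathcal G_{j,i_j}\Big)\le C\varepsilon q^{|J|}.$$
Summing over the indices proves (7.4).

Fix $a$ so small that $2(Ca)^{1/2}\le e^{-1}$. By (7.4) and Theorem 1, outside an event of probability $C\varepsilon e^{-cN}$, the event $\mathcal E_N$ implies
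$$\#\{1\le i\le N:v_i\ge a\}\ge N/2,\qquad|K|\le aL^4e^N.\tag{7.5}$$

**Step 2: from volume to conductance.** Assume (7.5). For each $i\in\{1,\dots,N\}$ with $v_i\ge a$, choose $j\in\mathbb Z$ maximizing $v_je^{-|i-j|}$. Let $\mathcal P$ be the set of chosen indices.

The chosen $j$ satisfies $v_j\ge ae^{|i-j|}$, so $\mathcal P\subset[-N,2N]$. By the triangle inequality,
$$v_m\le v_je^{|m-j|}\qquad(j\in\mathcal P,\ m\in\mathbb Z).\tag{7.6}$$
Each $j$ is chosen at most $1+2\log(v_j/a)\le2\sqrt{v_j/a}$ times. Thus
$$\sum_{j\in\mathcal P}\sqrt{v_j/a}\ge N/4.\tag{7.7}$$

For $J\subset\mathbb Z$, let $U(J)=\bigcup_{j\in J}H_j$. By (F1) and (F3), $w_U(x)\le Ce^{-c\sqrt{\kappa\varepsilon}\operatorname{dist}(x,U)}$. Hence, uniformly over all sufficiently large $\kappa$,
$$\varphi_{U(J)}(v)\le Ce^{-2\operatorname{dist}(i,J)}\qquad(v\in H_i).$$
For $J\subset\mathcal P$, (7.6) then gives
$$\sum_{v\in K}\varphi_{U(J)}(v)\le C_1L^4\sum_{j\in J}v_j,$$
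where $C_1\geq 1$ does not depend on $\kappa$. Take $\eta=1/(4C_1)$. Then fix $\kappa$ so large that $\lambda L^4a\ge128$. Let $S$ be the set from Proposition 4.1, and put
$$J=\{j\in\mathcal P:|S\cap H_j|<|K\cap H_j|/2\}.$$

*Case 1: $\sum_{j\in J}\sqrt{v_j/a}\ge N/8$.* Then $\sum_{j\in J}v_j\ge aN/8$, and
$$Y_{U(J)}\ge\tfrac14\lambda L^4\sum_{j\in J}v_j\ge4N.$$
There are at most $2^{3N+1}$ possible sets $J$. By Proposition 4.1(ii) and a union bound, this case has probability at most $C\varepsilon e^{-N}$.

*Case 2: $\sum_{j\in\mathcal P\setminus J}\sqrt{v_j/a}\ge N/8$.* For $j\in\mathcal P\setminus J$, (7.1) gives $\sum_{Q\subset H_j}c_Q(K)\ge cL^4v_j$. Apply (6.4) in this slab with $k=d-1$. Since $L^{d-2}\ge L^4$ and $v_j\ge a$, the lines in the slab contribute at least $cL^4\sqrt{v_j}$ to $W(K)$. Proposition 6.1 gives $\varepsilon^2\gamma(K)\ge cN$. By (3.2), this case has probability at most $C\varepsilon e^{-cN}$.

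By (7.7), one of the two cases holds. This proves (7.3). ∎

## 8. The lower bounds in Theorem 2

### 8.1 Radius

Let $s=p_c-\varepsilon$, $m=M\varepsilon^{-2}(1+\sqrt\varepsilon\,r)$ and $\mathcal A=\{\operatorname{Rad}K\ge r,\ |K|\le m\}$. By (2.1) and (F3), a sufficiently large constant $M$ gives
$$\mathbb P_s(|K|>m)\le C\varepsilon e^{-cM(1+\sqrt\varepsilon r)}\le\pi_s(r)/2.$$
Thus $\mathbb P_s(\mathcal A)\ge\pi_s(r)/2$, while $\mathbb P_{s-2\varepsilon}(\mathcal A)\le\pi_s(r)$. Lemma 2.1(b) gives $\mathbb P_p(\mathcal A)\ge e^{-C\varepsilon^2m}\pi_s(r)/4$. By (F3), this is the lower bound in (1.3).

### 8.2 Volume

For $n\le\varepsilon^{1-d/2}$ we have $\Phi(n)=\varepsilon^2n$, and Theorem 1 applies. Otherwise put $t=(n/\varepsilon)^{1/d}\ge\varepsilon^{-1/2}$, so that
$$\Phi(n)=\varepsilon^{5/2}t^{d-1}\ge t.$$
We find a cluster of size at least $n$ in a box of side $O(t)$, and then cut it off from infinity.

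Let $r=\lceil M't\rceil$ and $\Lambda=\Lambda_r$, where the constant $M'$ is chosen below. Let $\partial\Lambda$ be the inner vertex boundary. Write $T_x=K_\Lambda(x)$ and $b_x=|T_x\cap\partial\Lambda|$.

Given $T_x$, the edges not touching it have their original law. The full cluster $K(x)$ is finite if none of the at most $db_x$ neighbours of $T_x$ outside $\Lambda$ reaches infinity off $T_x$. By Harris' inequality,
$$\mathbb P_p(|K(x)|<\infty\mid T_x)\ge(1-\theta(p))^{db_x}\ge e^{-C_2\varepsilon b_x}.\tag{8.1}$$
Let
$$\mathcal B=\#\{y\in\partial\Lambda:|T_y|\ge\varepsilon^{-2}\}=\sum_{x\in\Lambda}\frac{b_x}{|T_x|}\mathbf 1\{|T_x|\ge\varepsilon^{-2}\}.$$
By (2.3), $\mathbb E_p\mathcal B\le C\varepsilon^{3/2}r^{d-1}$.

Write the exponent in (7.2) as $4c_2\Phi$, and let $m_0=M\varepsilon^{-2}$. Each $x\in\Lambda_{r/2}$ is connected to $\partial\Lambda$ with probability at least $\theta(p)$. If this happens and $|T_x|<3n$, then one of the following three events occurs.

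1. **$|T_x|\ge m_0$ and $C_2\varepsilon b_x\le c_2\Phi(|T_x|)$.** Use (8.1), (7.2) and $\Phi(2m)\le2\Phi(m)$. The part of this event on which $m\le|T_x|<2m$ has probability at most $C\varepsilon e^{-2c_2\Phi(m)}$. Sum over $m=2^km_0$, and fix $M$ so large that the total is at most $\theta(p)/4$.

2. **$x\leftrightarrow\partial\Lambda$ and $|T_x|<m_0$.** Apply Lemma 2.1(b) with $q=p$ and $h=\varepsilon$. By (F3) and (2.3), the square of the probability is at most $Ce^{CM}r^{-2}\varepsilon$. For large $M'$, the probability is at most $\theta(p)/4$.

3. **$m_0\le|T_x|<3n$ and $C_2\varepsilon b_x>c_2\Phi(|T_x|)$.** Since $\Phi(m)/m$ is nonincreasing, this implies $b_x/|T_x|\ge c\sqrt\varepsilon/t$. The expected number of such $x$ is at most
$$Ct\varepsilon^{-1/2}\,\mathbb E_p\mathcal B\le C\varepsilon r^d/M'.$$
For large $M'$, this is at most $\theta(p)|\Lambda_{r/2}|/4$.

Fix such an $M'$. Then some $x$ satisfies $\mathbb P_p(|T_x|\ge3n)\ge\theta(p)/4$.

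We next use a tree-splitting argument, as in [H4]. A tree with at least $3n$ vertices is the union of two edge-disjoint subtrees with at least $n$ vertices each. Applying this to a spanning tree of $T_x$, and using BK and (2.2),
$$\tfrac14\theta(p)\le\mathbb P_p(|T_x|\ge n)\,\mathbb P_p\big(\max_y|T_y|\ge n\big)\le C\varepsilon\,\mathbb P_p\big(\max_y|T_y|\ge n\big).$$
So $\max_y|T_y|\ge n$ with probability bounded away from zero. By Markov's inequality, this remains true if we also require $\mathcal B\le C\varepsilon^{3/2}r^{d-1}$ for a large constant $C$. Hence some $y\in\Lambda$ satisfies
$$\mathbb P_p\big(|T_y|\ge n,\ b_y\le C\varepsilon^{3/2}r^{d-1}\big)\ge cr^{-d}.$$
By (8.1) and translation invariance,
$$\mathbb P_p(n\le|K|<\infty)\ge cr^{-d}\exp(-C\varepsilon^{5/2}r^{d-1})\ge ce^{-C'\Phi(n)},$$
where the last step uses $\Phi(n)\ge t$. This completes the proof of Theorem 2. ∎
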